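\documentclass[reqno,11pt]{amsart}
\usepackage{amsmath,amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}{Definition}
\theoremstyle{remark}
\newtheorem{remark}{Remark}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb Z}
\newcommand{\aP}{\mathbb P}
\newcommand{\aE}{\mathbb E}
\newcommand{\PP}{\mathcal P}
\newcommand{\FF}{\mathcal F}
\newcommand{\var}{\operatorname{var}}

\title[A short proof of the slowdown estimate]
{A short proof of the slowdown estimate for ballistic random walk in random environment}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
For a random walk in a uniformly elliptic i.i.d.\ environment on $\Z^d$, $d\ge4$,
which satisfies condition $(T_\gamma)$, Berger proved that a linear slowdown at time
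$n$ has annealed probability at most $\exp(-(\log n)^\alpha)$ for every $\alpha<d$.
We give a short proof of this theorem. It uses blocks of a single size, and needs no
local limit theorem and no intersection estimate. The proof works for every $d\ge2$
and gives the stronger bound $\exp(-(\log n)^d/(\log\log n)^b)$.
\end{abstract}

\maketitle

\section{Introduction}

\subsection{Background}
Fix $d\ge2$ and $\eta>0$. An \emph{environment} $\omega$ assigns to every $x\in\Z^d$
a probability vector $\omega(x,\cdot)$ on $\{\pm e_i\}_{i=1}^d$. We consider only
\emph{uniformly elliptic} environments, those with $\omega(x,e)\ge\eta$ for all $x$
and $e$. Let $P$ be a law under which the vectors $\omega(x,\cdot)$ are i.i.d., and
let $E$ be its expectation. The random walk in random environment (RWRE) is the
Markov chain $\{X_n\}$ that steps from $x$ to $x+e$ with probability $\omega(x,e)$.
Started at $x$, it has the \textbf{quenched} law $P^x_\omega$ and the
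\textbf{annealed} law $\aP^x=\int P_\omega^x\,dP(\omega)$. A missing superscript
means $x=0$, and $\aE$ is the annealed expectation. The walk is \emph{ballistic} if
$X_n/n$ converges almost surely to a deterministic $v\ne0$.

\subsection{Large deviations for RWRE}
The law $P$ is \emph{plain nestling} if the convex hull of the support of the drift
$\sum_e e\,\omega(0,e)$ has $0$ in its interior. For a ballistic walk of this kind,
Varadhan \cite{Var} showed that the annealed rate function of $X_n/n$ vanishes on the
whole segment from $0$ to $v$. The slowdown problem asks for the subexponential rate
at which
\begin{equation}\label{eq:slow}
\aP\left(\left\|\frac{X_n}{n}-a\right\|_\infty<\epsilon\right)
\end{equation}
decays when $a\neq v$ lies on this segment and $\epsilon<\|a-v\|_\infty$.

\subsection{Ballisticity conditions}
For $\ell\in S^{d-1}$ put $T^{(\ell)}_L=\inf\{n\ge0:\langle X_n,\ell\rangle\ge L\}$,
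and for $V\subseteq\Z^d$ put $T_V=\inf\{n\ge0:X_n\in V\}$. Our assumption is due to
Sznitman \cite{Sz01,Sz02}.

\begin{definition}\label{def:T}
Let $0<\gamma\le1$. Condition $(T_\gamma)$ holds if there is a non-empty open set of
directions $\ell$, for each of which there are $C,c>0$ with
\[
\aP\big(T_L^{(-\ell)}<T_L^{(\ell)}\big)\le Ce^{-cL^\gamma}\qquad\text{for all }L>0.
\]
\end{definition}

These conditions are now known to be equivalent for all values of $\gamma$
\cite{Sz02,DR,BDR,GR}, and a recent preprint \cite{OAI} derives ballisticity from
directional transience alone. We use neither fact.

\subsection{Known slowdown results}
In the plain nestling case, a ball of radius of order $\log n$ in which the drifts
point inwards can hold the walk for a time of order $n$. This bounds \eqref{eq:slow}
from below by $\exp(-C(\log n)^d)$. For $\gamma>1/2$, Sznitman \cite{Sz02} obtained
the upper bound $\exp(-(\log n)^\alpha)$ for $\alpha<2d/(d+1)$. The main theorem of
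Berger \cite{Ber} is that for $d\ge4$ and any $\gamma>0$ this upper bound holds for
all $\alpha<d$.

Berger's proof starts from a bound on the intersections of two walks and derives an
almost local quenched central limit theorem. It then builds, on a hierarchy of scales,
a corrected walk that can be steered around bad blocks. Drewitz and Ram\'irez
\cite{DR} adapted the method to exit probabilities from slabs. Peretz \cite{Per}
extended it to $d=3$ by means of new intersection estimates, and lists $d=2$ as open.

\subsection{Main result}

\begin{theorem}\label{thm:main}
Let $d\ge2$, and let $P$ be i.i.d., uniformly elliptic and satisfy $(T_\gamma)$ for
some $0<\gamma\le1$. Then the walk is ballistic, and its velocity $v$ satisfies
\begin{equation}\label{eq:main}
\aP\left(\left\|\frac{X_n}{n}-v\right\|_\infty>\delta\right)
\le\exp\left(-\frac{(\log n)^d}{(\log\log n)^b}\right)
\end{equation}
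for every $\delta>0$, every $b>8(d+1)/\gamma$ and all large $n$. In particular, if
$\epsilon<\|a-v\|_\infty$ and $\alpha<d$, then \eqref{eq:slow} is smaller than
$e^{-(\log n)^\alpha}$ for all large $n$.
\end{theorem}

The last assertion follows from \eqref{eq:main} with
$\delta=\|a-v\|_\infty-\epsilon$. For $d\ge4$ it is Berger's theorem, and for $d=2,3$
it was conjectured in \cite{Ber}.

\subsection{Remark about the method}
Let $e^{-f(x)}$ be the quenched probability of escaping from $x$ to a distant
hyperplane. Instead of looking for a good route for one walk, we estimate the
\emph{sum} of $f$ over many starting points. To see why this helps, imagine that the
walk jumps from each hyperplane to the next according to independent random
probability vectors $p(x,\cdot)$. Then
\[
f(x)=-\log\sum_yp(x,y)e^{-f(y)}\le\sum_yp(x,y)f(y).
\]
By translation invariance, the linear average on the right conserves the sum of $f$
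over a hyperplane in the mean. The gap in Jensen's inequality is comparable to a
variance, and is therefore large enough to absorb the fluctuations of $p$. As a result
the sum has an exponential moment. On the other hand, if $f(0)$ is of order $L$, then
by ellipticity the sum is at least of order $L\cdot L^{d-1}$. With $L$ of order
$\log n$, this accounts for the exponent $d$. The actual proof must also allow for
backtracking, which is the source of the factor $(\log\log n)^b$.

Several ingredients are borrowed. The reductions in Sections \ref{sec:reg} and
\ref{sec:red} follow Sznitman \cite{Sz01,Sz02} and Berger \cite{Ber}. The use of
ellipticity to reach many starting points is also Sznitman's, and a walk conditioned
to leave blocks through their fronts appears in \cite{Ber}. Lemma \ref{lem:site} rests
on a one-site decomposition of the kind used by Kalikow \cite{Kal}, and Lemma
\ref{lem:holder} is a standard device, see \cite{Jan}. The weighting of logarithms by
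a conserved mass resembles Sabot's use of flows in Dirichlet environments \cite{Sab}.
Martingales that expose the environment gradually were used in \cite{BS,BZ,Ber},
together with intersection estimates. We expose it \emph{against} the direction of
motion. The probability of arriving at a newly exposed site is then still averaged,
and no intersection estimate is required.

\subsection{Structure of the paper}
Section \ref{sec:reg} recalls the regeneration structure, which is the only input we
take from the theory of RWRE, and reduces Theorem \ref{thm:main} to a tail bound for
the first regeneration time. Section \ref{sec:prel} introduces blocks and an auxiliary
walk. Section \ref{sec:var} shows that the Jensen gap absorbs the fluctuations near
one block. Section \ref{sec:red} reduces the tail bound to an estimate on quenched
escape probabilities, which is proved in Section \ref{sec:proof}.

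\subsection{Remark about notation}
We write $\|\cdot\|$ for the $\ell^\infty$ norm, call $\bar x=\langle x,e_1\rangle$
the \emph{level} of $x$, and put $\kappa=\log(1/\eta)>1$. The positive constants $C$
and $c$ depend only on $d,\eta,\gamma$ and $P$, and may differ between occurrences.

\section{Regeneration times}\label{sec:reg}

\begin{definition}
A time $t\ge1$ is a \emph{regeneration time} if $\bar X_s<\bar X_t\le\bar X_{s'}$
whenever $s<t\le s'$. We list these times as $\tau_1<\tau_2<\cdots$ and set
$\tau_0=0$. The \emph{$k$-th piece} of the walk is the path
$(X_{\tau_{k-1}+n}-X_{\tau_{k-1}})_{0\le n\le\tau_k-\tau_{k-1}}$.
\end{definition}

\begin{theorem}[\cite{SZ} and {\cite[Section 1]{Sz02}}]\label{thm:reg}
Assume $(T_\gamma)$. After a suitable permutation and reflection of the coordinate
axes, the following hold under $\aP$.
\begin{enumerate}
\item Almost surely all the $\tau_k$ are finite.
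\item\label{it:iid} The pieces are independent. For $k\ge2$, the $k$-th piece has the
law of the first one conditioned on the event $\{\bar X_n\ge0\text{ for all }n\}$,
which has positive probability.
\item\label{it:rad} $\aP\big(\max_{n\le\tau_1}\|X_n\|\ge r\big)\le Ce^{-cr^\gamma}$
for all $r>0$.
\end{enumerate}
\end{theorem}

\begin{remark}
In \cite{Sz02} the slab condition is stated with $T^{(-\ell)}_{rL}$ in place of
$T^{(-\ell)}_L$, for every $r>0$. That form follows from Definition \ref{def:T}.
Indeed, let $\ell'$ range over $\ell$ and the directions of $\ell\pm\theta e_i$, with
$\theta>0$ small. The set
$V=\{x:\langle x,\ell\rangle<L,\ \langle x,\ell'\rangle>-rL\text{ for all }\ell'\}$
has $O(L^d)$ sites. If $T^{(-\ell)}_{rL}<T^{(\ell)}_L$, the walk leaves $V$ at a point
where $\langle\cdot,\ell'\rangle\le-rL$ for some $\ell'$. Let $x\in V$ maximize
$\langle\cdot,\ell'\rangle$ along the path up to then. After its first visit to $x$,
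the walk loses $rL$ in direction $\ell'$ before it gains $rL$. Now apply the quenched
Markov property and sum over $x$ and $\ell'$.
\end{remark}

From now on the assumptions of Theorem \ref{thm:main} are in force, and the axes are
as in Theorem \ref{thm:reg}. That theorem controls the spatial size of a piece. Our
task is to control its duration.

\begin{proposition}\label{prop:tau}
For every $b>8(d+1)/\gamma$ and all large $u$,
\[
\aP(\tau_1>u)\le\exp\left(-\frac{(\log u)^d}{(\log\log u)^b}\right).
\]
\end{proposition}

\begin{proof}[Proof of Theorem \ref{thm:main} assuming Proposition \ref{prop:tau}]
Let $t_k=\tau_k-\tau_{k-1}$. By Part \ref{it:iid} of Theorem \ref{thm:reg},
$\aP(t_k>u)\le C\aP(\tau_1>u)$. Since $d\ge2$, this gives $\aE t_2<\infty$. Put
$v=\aE(X_{\tau_2}-X_{\tau_1})/\aE t_2$, so that $\bar v>0$ and $\|v\|\le1$. For a
given $n$, the variables
\[
\zeta_k=(X_{\tau_k}-X_{\tau_{k-1}}-t_kv)\,\mathbf 1_{\{t_k\le n^{1/4}\}},
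\qquad k\ge2,
\]
are i.i.d.\ and bounded in norm by $2n^{1/4}$. Their mean tends to $0$ as
$n\to\infty$, by dominated convergence. If $t_1,\dots,t_{n+1}\le n^{1/4}$, and
$k\le n$ is the index with $\tau_k\le n<\tau_{k+1}$, then
\[
\|X_n-nv\|\le\Big\|\sum_{i=2}^k\zeta_i\Big\|+4n^{1/4}.
\]
We apply Hoeffding's inequality to each coordinate and each $k\le n$. For large $n$
this gives
\[
\aP(\|X_n-nv\|>\delta n)\le Cn\,\aP(\tau_1>n^{1/4})+2dn\,e^{-\delta^2\sqrt n/32}.
\]
Proposition \ref{prop:tau}, with a slightly smaller $b$, now yields \eqref{eq:main}.
The bound is summable in $n$, so $X_n/n\to v$ almost surely.
\end{proof}

\section{Preliminaries}\label{sec:prel}

\subsection{Blocks and the auxiliary walk}
Let $m\ge2$ be an integer. Its value will be chosen in \eqref{eq:scales}.

\begin{definition}
The \emph{block} around $x\in\Z^d$ and its \emph{front} are
\begin{align*}
\PP(x)&=\{y\in\Z^d:|\bar y-\bar x|<m,\ \|y-x\|\le m^2\},\\
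\partial^+\PP(x)&=\{y\in\Z^d:\bar y=\bar x+m,\ \|y-x\|\le m^2\}.
\end{align*}
We also let $Q(x)=\{y\in\Z^d:\|y-x\|\le2m^2\}$ and $K=|Q(x)|=(4m^2+1)^d$.
\end{definition}

For $y\in\partial^+\PP(x)$, let $q(x,y)$ be the $P^x_\omega$-probability that the
first position of the walk outside $\PP(x)$ is $y$. For other $y$ let $q(x,y)=0$. Put
\[
s(x)=\sum_yq(x,y)\ge\eta^m,\qquad p(x,y)=\frac{q(x,y)}{s(x)}.
\]
The \emph{auxiliary walk} is the Markov chain with kernel $p$. Each of its steps
raises the level by $m$, and $p(x,\cdot)$ depends only on the environment in $\PP(x)$.
Hence the two-step law $p^2(x,\cdot)$ is supported in $Q(x)$ and depends only on the
environment there.

We average functions over one step in two ways:
\[
Ag(x)=\sum_yp(x,y)g(y),\qquad Mg(x)=-\log\sum_yp(x,y)e^{-g(y)}.
\]
Both operators are monotone and commute with the addition of constants. Both $Ag(x)$
and $Mg(x)$ lie between the minimum and the maximum of $g$ on $\partial^+\PP(x)$. By
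Jensen's inequality, $Mg\le Ag$.

\subsection{Two simple estimates}
The error made in replacing $q$ by $p$ will be measured by
\[
\rho(x)=\max_{y\in\partial^+\PP(x)}\log\frac1{s(y)}\ \in[0,\kappa m].
\]
Note that $\rho(x)$ depends only on the sites of $Q(x)$ whose level exceeds $\bar x$.

\begin{lemma}\label{lem:rho}
$E\rho(x)\le Ce^{-cm^\gamma}$.
\end{lemma}

\begin{proof}
Suppose that each of the first $m$ pieces stays at distance less than $m$ from its
starting point. Then up to time $\tau_m$ the walk has norm less than $m^2$ and level
greater than $-m$, and $\bar X_{\tau_m}\ge m$. So it leaves $\PP(0)$ through the
front. Theorem \ref{thm:reg} therefore gives $E(1-s(y))\le Cme^{-cm^\gamma}$ for every
$y$. For $s\in[\eta^m,1]$ we have $\log(1/s)\le2\kappa m(1-s)$, as one sees by
treating $s\ge1/2$ and $s<1/2$ separately. It remains to sum over
$y\in\partial^+\PP(x)$ and to absorb the powers of $m$ by decreasing $c$.
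\end{proof}

\begin{lemma}\label{lem:holder}
Let $U\subset\Z^d$ be finite, and for $x\in U$ let $\xi(x)$ be a bounded function of
the environment in $Q(x)$. Then
\[
E\exp\Big(\frac1K\sum_{x\in U}\xi(x)\Big)\le\prod_{x\in U}\big(Ee^{\xi(x)}\big)^{1/K}.
\]
\end{lemma}

\begin{proof}
Split the sum according to the $K$ cosets of $(4m^2+1)\Z^d$, and apply H\"older's
inequality to the $K$ resulting factors. Within one coset the cubes $Q(x)$ are
disjoint, so the variables $\xi(x)$ are independent.
\end{proof}

\section{Variance estimates}\label{sec:var}

\subsection{Changing the environment at one site}

\begin{lemma}\label{lem:site}
If $\omega$ and $\omega'$ differ only at one site $z$, then their kernels satisfy
$p_{\omega'}(x,y)\le\eta^{-4}p_\omega(x,y)$ for all $x$ and $y$.
\end{lemma}

\begin{proof}
We may assume that $z\in\PP(x)$ and $y\in\partial^+\PP(x)$. Let $T$ be the exit time
from $\PP(x)$ and let $T_z=T_{\{z\}}$. Summing over the number of returns to $z$ gives
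\[
q(x,y)=P^x_\omega(X_T=y,\,T<T_z)+P^x_\omega(T_z<T)\,
\frac{\sum_e\omega(z,e)P_\omega^{z+e}(X_T=y,\,T<T_z)}
{\sum_e\omega(z,e)P_\omega^{z+e}(T<T_z)}.
\]
The vector $\omega(z,\cdot)$ enters only where it is displayed, and each ratio
$\omega'(z,e)/\omega(z,e)$ lies in $[\eta,\eta^{-1}]$. So $q(x,y)$ changes by a factor
in $[\eta^2,\eta^{-2}]$, and the same is then true of $s(x)$.
\end{proof}

\subsection{The Jensen gap absorbs the fluctuations}
We use the Efron--Stein inequality, in the form proved in \cite{Ste}. Let $F$ be a
bounded function of finitely many independent variables, and let $F^{(i)}$ be obtained
by replacing the $i$-th variable with an independent copy. Then
$\var F\le\frac12\sum_iE(F^{(i)}-F)^2$.

For $S\subseteq\Z^d$, let $E_S$ and $\var_S$ denote the mean and the variance with
respect to the environment in $S$, the rest of the environment being held fixed. Set
\[
\lambda=m^{-2d-3}.
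\]

\begin{proposition}\label{prop:local}
The following holds for all $m\ge m_0(d,\eta)$. Let $x\in\Z^d$ and $S\subseteq\Z^d$,
and fix any environment outside $S$. Let $g$ be a function on the hyperplane
$\{y:\bar y=\bar x+2m\}$ which does not depend on the environment in $S$ and satisfies
$|g(y)-g(y')|\le\kappa\|y-y'\|_1$. Then
\[
W=(M^2g+AMg)(x)-E_S\big[(A^2g+AMg)(x)\big]
\]
satisfies $E_Se^{\lambda W}\le1$.
\end{proposition}

\begin{proof}
Put $a_0=M^2g(x)$, $a_1=AMg(x)$ and $a_2=A^2g(x)$, so that $a_0\le a_1\le a_2$. These
three numbers, and the values of $g$ in $Q(x)$, lie in a fixed interval of length
$\beta=4d\kappa m^2$. Let $D=a_2-a_0\in[0,\beta]$ be the Jensen gap for two steps, and
let $\mu=p^2(x,\cdot)$.

We first show that $D$ controls the variance of $g$ under $\mu$. We have
\[
\sum_y\mu(y)e^{-(g(y)-a_0)}=1\qquad\text{and}\qquad\sum_y\mu(y)(g(y)-a_0)=D.
\]
For $|t|\le\beta$ we have the elementary inequality
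$e^{-t}-1+t\ge t^2/(2+|t|)\ge t^2/(2\beta)$. Taking $t=g(y)-a_0$ and averaging, we get
\begin{equation}\label{eq:gap}
\sum_y\mu(y)(g(y)-a_2)^2\le\sum_y\mu(y)(g(y)-a_0)^2\le2\beta D.
\end{equation}

Next we show that $D$ also controls the variance of $a_2$. Change the environment at
one site of $S$, and let $\mu'$ and $a_2'$ be the new values of $\mu$ and $a_2$. Lemma
\ref{lem:site} gives $\mu'\le\eta^{-8}\mu$, so by \eqref{eq:gap}
\[
(a_2'-a_2)^2\le\sum_y\mu'(y)(g(y)-a_2)^2\le2\eta^{-8}\beta D.
\]
Since $a_2$ depends on at most $K$ sites of $S$, the Efron--Stein inequality yields
\[
\var_S(a_2)\le\eta^{-8}K\beta\,E_SD.
\]

Finally, let $D'=a_2-a_1\in[0,D]$. Then
\[
W=2(a_2-E_Sa_2)-D-(D'-E_SD').
\]
Consequently $E_SW=-E_SD$, and
\[
E_SW^2\le12\var_S(a_2)+6E_SD^2\le(12\eta^{-8}K+6)\beta\,E_SD\le\lambda^{-1}E_SD
\]
for large $m$, because $K\beta=O(m^{2d+2})$. Also $\lambda|W|\le2\lambda\beta\le1$. As
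$e^t\le1+t+t^2$ for $|t|\le1$, we conclude that
\[
E_Se^{\lambda W}\le1-\lambda E_SD+\lambda^2E_SW^2\le1.\qedhere
\]
\end{proof}

\section{Reduction to quenched escape probabilities}\label{sec:red}

Let $C_0=2d\kappa+1$. For a large integer $L$, set
\begin{equation}\label{eq:scales}
N=\big\lceil L^{(d+1)/\gamma}\big\rceil,\qquad
m=\big\lceil(\log L)^{2/\gamma}\big\rceil.
\end{equation}
Let $\pi(x)$ be the $P^x_\omega$-probability that the walk reaches level $\bar x+N$
before it returns to $x$.

\begin{proposition}\label{prop:escape}
For all large $L$,
\[
P\big(\pi(0)<e^{-C_0L}\big)\le2\exp\big(-L^d/m^{4d+4}\big).
\]
\end{proposition}

\begin{proof}[Proof of Proposition \ref{prop:tau} assuming Proposition \ref{prop:escape}]
Take $L=\lfloor(\log u)/(2C_0)\rfloor$, so that $e^{-C_0L}\ge u^{-1/2}$. Let
$B=\{x:\|x\|<N/2\}$, and note that $|B|$ is at most a power of $\log u$. If
$\tau_1>u$, then either the first piece leaves $B$, or some $x\in B$ is visited at
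least $u/|B|$ times before the walk leaves $B$.

Suppose that $\pi(x)\ge u^{-1/2}$ for all $x\in B$. Then after each visit to $x$, the
walk has probability at least $u^{-1/2}$ of leaving $B$ before returning to $x$. So the
second alternative has quenched probability at most
\[
|B|(1-u^{-1/2})^{u/|B|-1}\le e^{-u^{1/3}}.
\]
By Part \ref{it:rad} of Theorem \ref{thm:reg}, Proposition \ref{prop:escape} and
translation invariance,
\[
\aP(\tau_1>u)\le Ce^{-cL^{d+1}}+2|B|\exp\big(-L^d/m^{4d+4}\big)+e^{-u^{1/3}}.
\]
Since $m^{4d+4}\le C(\log\log u)^{8(d+1)/\gamma}$, the proposition follows.
\end{proof}

\section{Proof of main result}\label{sec:proof}

It remains to prove Proposition \ref{prop:escape}. Let $L$ be large, and let $N$ and
$m$ be as in \eqref{eq:scales}. For $j\ge0$ define
\begin{align*}
H_j&=\{x:\bar x=jm\},& S_j&=\{x:jm\le\bar x<(j+1)m\},\\
\Lambda_j&=\{x\in H_j:\|x\|\le L+jm^2\},&
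\FF_j&=\sigma\big(\omega(x,\cdot):\bar x\ge jm\big).
\end{align*}
The $\sigma$-algebras $\FF_j$ decrease with $j$. The conditional expectation
$E[\,\cdot\,|\FF_j]$ is integration over the environment below level $jm$, and
therefore
\begin{equation}\label{eq:fubini}
E[\,\cdot\,|\FF_{j+1}]=E\big[E_{S_j}(\cdot)\,\big|\,\FF_j\big].
\end{equation}

\subsection{The cost of escape}
For $1\le j\le N$ and $x\in H_j$, let
\[
f(x)=-\log P^x_\omega\big(T_{H_N}<T_{H_{j-1}}\big)\ \in[0,\kappa Nm].
\]
The function $f$ vanishes on $H_N$, and its restriction to $H_j$ is
$\FF_{j-1}$-measurable. By ellipticity, applied to a shortest path inside $H_j$,
\begin{equation}\label{eq:lip}
|f(x)-f(y)|\le\kappa\|x-y\|_1\qquad\text{for }x,y\in H_j.
\end{equation}
If $j<N$, one way to get from $x\in H_j$ to $H_N$ before $H_{j-1}$ is to leave
$\PP(x)$ through its front and then reach $H_N$ before $H_j$. Hence
$e^{-f(x)}\ge\sum_yq(x,y)e^{-f(y)}$, that is,
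\begin{equation}\label{eq:rec}
f(x)\le Mf(x)+\log\frac1{s(x)}.
\end{equation}

\subsection{The total cost}
Start one auxiliary walk from each site of $\Lambda_0$. The quenched expected number of
these walks that pass through $x\in H_j$ is
\[
\nu(x)=\sum_{z\in\Lambda_0}p^j(z,x).
\]
It vanishes unless $x\in\Lambda_j$, and it depends only on the environment below level
$jm$. By translation invariance,
\begin{equation}\label{eq:mass}
E[\nu(x)\,|\,\FF_j]=E\nu(x)=\sum_{z\in\Lambda_0}E\,p^j(0,x-z)\le1.
\end{equation}
This is all we need to know about the way the walks spread out. For $0\le j\le N-1$,
define
\[
\Psi_j=\sum_{x\in\Lambda_j}E\big[\nu(x)\,(Af+Mf)(x)\,\big|\,\FF_j\big].
\]
The reason for using $Af+Mf$ is that each step of the auxiliary walk depends on two
slabs, so its Jensen gap has to be shared between them. Since $f=0$ on $H_N$, while
$\nu=1$ on $\Lambda_0$ and $f|_{H_1}$ is $\FF_0$-measurable,
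\begin{equation}\label{eq:ends}
\Psi_{N-1}=0\qquad\text{and}\qquad\Psi_0\ge2|\Lambda_0|\min_{\Lambda_1}f.
\end{equation}

\begin{lemma}\label{lem:moment}
For all large $L$, $E\exp\big(\frac{\lambda}{2K}\Psi_0\big)\le2$.
\end{lemma}

\begin{proof}
Fix $0\le j\le N-2$. For $x\in\Lambda_j$ let
\begin{align*}
W(x)&=(M^2f+AMf)(x)-E_{S_j}\big[(A^2f+AMf)(x)\big],\\
Z(x)&=E[\nu(x)W(x)\,|\,\FF_j].
\end{align*}

We begin by comparing $\Psi_j$ with $\Psi_{j+1}$. Applying \eqref{eq:rec} at the points
of $\partial^+\PP(x)$, we get
\[
(Af+Mf)(x)\le(AMf+M^2f)(x)+2\rho(x).
\]
On the other hand, $\nu(y)=\sum_{x\in\Lambda_j}\nu(x)p(x,y)$ for $y\in H_{j+1}$, and
$\nu(x)$ does not depend on the environment in $S_j$. So by \eqref{eq:fubini},
\[
\Psi_{j+1}=\sum_{x\in\Lambda_j}
E\Big[\nu(x)\,E_{S_j}\big[(A^2f+AMf)(x)\big]\,\Big|\,\FF_j\Big].
\]
As $\rho(x)$ is non-negative and $\FF_j$-measurable, the last two displays and
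\eqref{eq:mass} give
\[
\Psi_j-\Psi_{j+1}\le\sum_{x\in\Lambda_j}\big(Z(x)+2\rho(x)\big).
\]
We sum over $j$. With $U=\Lambda_0\cup\dots\cup\Lambda_{N-2}$, the result is
\begin{equation}\label{eq:tele}
\Psi_0\le\sum_{x\in U}Z(x)+2\sum_{x\in U}\rho(x).
\end{equation}

Consider the first sum, and let $x\in\Lambda_j$. The variable $W(x)$ involves $f$ only
on $H_{j+2}$, where $f$ is $\FF_{j+1}$-measurable and satisfies \eqref{eq:lip}. So
Proposition \ref{prop:local} gives $E_{S_j}e^{\lambda W(x)}\le1$, whatever the
environment outside $S_j$ is. By \eqref{eq:mass}, $Z(x)$ is the integral of $W(x)$
against a measure of total mass at most one. Placing the missing mass at the value $0$
and using Jensen's inequality, we obtain
\[
e^{\lambda Z(x)}\le1+E\big[\nu(x)\big(e^{\lambda W(x)}-1\big)\,\big|\,\FF_j\big].
\]
Since $\nu(x)$ does not depend on the environment in $S_j$, Fubini's theorem gives
$E_{S_j}e^{\lambda Z(x)}\le1$.

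Once the environment at levels $(j+1)m$ and higher is fixed, $Z(x)$ is a function of
the environment in $S_j\cap Q(x)$ alone. Therefore Lemma \ref{lem:holder} shows that
\[
E\Big[\exp\Big(\frac\lambda K\sum_{x\in\Lambda_j}Z(x)\Big)\,\Big|\,\FF_{j+1}\Big]\le1.
\]
For $i>j$, the variables $Z(x)$ with $x\in\Lambda_i$ are $\FF_{j+1}$-measurable. We may
thus apply this bound for $j=0,1,\dots,N-2$ in turn, and get
\begin{equation}\label{eq:Z}
E\exp\Big(\frac\lambda K\sum_{x\in U}Z(x)\Big)\le1.
\end{equation}

For the second sum, note that $0\le2\lambda\rho(x)\le1$, so
$Ee^{2\lambda\rho(x)}\le1+4\lambda E\rho(x)$. By Lemma \ref{lem:rho} and
\eqref{eq:scales}, $E\rho(x)\le Ce^{-c(\log L)^2}$, whereas $|U|$ is at most a power of
$L$. Hence, by Lemma \ref{lem:holder} again,
\begin{equation}\label{eq:rho}
E\exp\Big(\frac{2\lambda}K\sum_{x\in U}\rho(x)\Big)
\le\exp\big(C|U|e^{-c(\log L)^2}\big)\le2.
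\end{equation}
The lemma follows from \eqref{eq:tele}, \eqref{eq:Z}, \eqref{eq:rho} and the
Cauchy--Schwarz inequality.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:escape}]
We have $|\Lambda_0|\ge L^{d-1}$, and $\lambda/K\ge m^{-4d-4}$ for large $L$. By
\eqref{eq:ends}, Lemma \ref{lem:moment} and Markov's inequality,
\[
P\Big(\min_{\Lambda_1}f>L\Big)\le P\big(\Psi_0\ge2L^d\big)
\le2\exp\big(-L^d/m^{4d+4}\big).
\]
Outside this event there is a site $y\in\Lambda_1$ with $f(y)\le L$. The walk can go
straight from $0$ to $me_1$, and then inside $H_1$ to $y$, in
$\|y\|_1\le d(L+m^2)\le2dL$ steps. From $y$ it reaches $H_N$ before $H_0$ with
probability at least $e^{-L}$. Such a path attains level $N$ without returning to $0$,
so
\[
\pi(0)\ge\eta^{2dL}e^{-L}=e^{-C_0L}.
\]
This proves Proposition \ref{prop:escape}, and with it Proposition \ref{prop:tau} and
Theorem \ref{thm:main}.
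\end{proof}

\end{document}
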